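\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\xor}{\mathrm{xor}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\Encode}{\mathsf{Encode}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bf Indistinguishability obfuscation from bilinear maps and one sparse LPN
assumption with a partitioned seed encoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Indistinguishability obfuscation (iO) implies a wide range of cryptographic primitives. Its
constructions from well-studied problems combine bilinear maps with two further assumptions, one of
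which is learning parity with noise (LPN) modulo the order of the group. That assumption is there
because bilinear maps evaluate only quadratic polynomials, and quadratic pseudorandom generators over
the integers have been conjectured not to exist. We show that noisy $k$-sparse linear equations in $n$
unknowns over a field of characteristic two and polynomial size can be evaluated exactly by integer
bilinear forms on a polynomially shorter seed, once there are $n^{\lceil k/2\rceil+\Omega(1)}$
equations. The encoding expands each block of the secret into low-degree monomials and partitions the
rare errors into small cells. If such equations are pseudorandom, the hypothesis of Barak, Hopkins,
Jain, Kothari and Sahai that no expanding quadratic generator exists is false. If they are
subexponentially pseudorandom, they give iO together with the subexponential decision linear
assumption alone. Over large fields, this number of equations lies below the thresholds of the known
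polynomial-time attacks, and we prove security against all linear tests. The assumption is not known
to follow from those used in earlier constructions.
\end{abstract}

\section{Introduction}\label{sec.intro}

An indistinguishability obfuscator compiles a circuit so that the compiled versions of two equivalent
circuits of the same size cannot be told apart \citep{Barak2001}. Together with one-way functions, it
yields functional encryption, deniable encryption and many other primitives
\citep{Garg2013,Sahai2014}. Finding a small set of assumptions that implies iO is therefore a central
problem in cryptography.

Constructions are of three types: those using multilinear maps \citep[][among others]{Garg2013,Lin2017};
those using lattices with new circularity or leakage assumptions \citep[][among others]{Gay2021,Wee2021};
and those using bilinear maps. The third type includes the constructions from well-studied problems.
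\citet{JLS2021} used four assumptions. \citet{JLS2022} reduced these to three: the decision linear
assumption (DLIN), LPN over a large prime field, and a polynomial-stretch pseudorandom generator (PRG)
in $\mathsf{NC}^0$. \citet{Ragavan2024} replaced the last of these by sparse LPN over $\F_2$. In each
case, LPN modulo the group order is used to bring a computation of constant degree down to degree two
in the secret data. To our knowledge, it has remained open whether bilinear maps and a single LPN-type
assumption suffice.

The direct route is a PRG that is already quadratic. \citet{Lin2017} proposed generators in which each
output depends on two of $N$ blocks of $w$ bits, and made them quadratic by tabulating all functions
of each block. This requires more than $N2^{w}$ outputs by a polynomial factor. Their parameters were
broken by \citet{Lombardi2017} and \citet{BBKK2018}. Later candidates used quadratic polynomials over
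the integers that only need to hide a small perturbation \citep{Agrawal2019,Ananth2019}.
\citet{BHJKS2019} broke the quadratic candidates, and put forward the hypothesis that every such
generator with polynomial stretch is insecure, whatever the distribution of its seed.

A small example shows the difficulty. Take $m=n^{5/2}$ noisy linear equations in $n$ unknowns over
$\F_q$, where $q\approx n$ is a power of two and each equation involves four unknowns. The known
spectral attack needs about $n^3$ equations \citep{Kocurek2025}. Apart from noise, each output bit is
the exclusive or of two parities, and each parity reads the bits of one pair of unknowns. Tabulating
all parities of all pairs takes about $n^4$ numbers. Tabulating only those that occur takes about $m$
numbers. Neither seed is shorter than the output.

We give a seed of length $m^{1-\Omega(1)}$ for this example. The idea is that the table need not be
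exact. By the argument of \citet{Alman2017} for the non-rigidity of the Walsh--Hadamard matrix, nearly
all parities of a block are linear functions of a short list of its monomials. The exceptions are
sparse, and sparse vectors have short bilinear descriptions \citep{JLS2021}. The contributions are
i) an unconditional bilinear encoding of such noisy codewords, computable in sublinear amortized time;
ii) unconditional quadratic generators with polynomial stretch that fool all linear and low-degree
tests over the Boolean cube; iii) a refutation of the hypothesis of \citet{BHJKS2019} under sparse LPN
over large binary fields; and iv) iO from this one assumption and DLIN.

Section \ref{sec.methods} states the assumption and the decomposition behind the encoding. Section
\ref{sec.algo} gives the algorithm and its cost. Section \ref{sec.security} treats quadratic
generators and their security, and Section \ref{sec.io} applies them to obfuscation. Section
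\ref{sec.disc} discusses the limits of the results. Proofs are in the Supplementary Material.

\section{Methods}\label{sec.methods}

\subsection{Two-block LPN setup}\label{sec.setup}

Logarithms are to base two. Two distributions indexed by $N$ are \emph{indistinguishable} if every
family of polynomial-size circuits has negligible advantage. They are \emph{subexponentially
indistinguishable} if, for some constant $\zeta>0$, every such family has advantage at most
$2^{-N^\zeta}$ for large $N$.

A matrix $A\in\F_2^{m\times d}$ is \emph{$(N,w)$-two-block} if there are $N$ sets of at most $w$
columns, called blocks, such that every row is supported in the union of two blocks. Blocks may
overlap. We delete zero columns, so that $d\le Nw$. For $s\in\F_2^d$, let the \emph{label}
$u_a\in\F_2^w$ be the restriction of $s$ to block $a$, padded with zeros. Then
\begin{equation}\label{eq.row}
(As)_i=\ip{\alpha_i}{u_{a(i)}}+\ip{\alpha'_i}{u_{a'(i)}} \pmod 2
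\end{equation}
for public vectors $\alpha_i,\alpha_i'\in\F_2^w$ and public blocks $a(i),a'(i)$. Given constants
$\gamma,\delta\in(0,1)$ and $C\ge1$, we always take
\begin{equation}\label{eq.par}
m=\lceil N^{1+\gamma}\rceil,\qquad w=\lceil C\log N\rceil,\qquad
b=2^{\lfloor\delta\log N\rfloor}.
\end{equation}

\begin{assumption}[Two-block LPN]\label{ass}
For some $\gamma,\delta,C$ and all large $N$, there is an $(N,w)$-two-block matrix $A=A_N$ with $m$
rows such that $As+e$ is indistinguishable from uniform on $\F_2^m$. Here $s$ is uniform, and the
entries of $e$ are independent and equal to one with probability $1/b$.
\end{assumption}

The stretch $\gamma$ and the noise exponent $\delta$ may be arbitrarily small, and the block length
$C\log N$ may have an arbitrarily large constant.

The main instance is sparse LPN \citep{Alekhnovich2003} over a field $\F_q$ with $q=\poly(n)$ a power
of two. Let $M$ have $n$ columns and a constant number $k$ of nonzero entries in each row. Let each
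entry of $e$ be uniform in $\F_q$ with probability $\mu$, and zero otherwise. Suppose that $Ms+e$ is
pseudorandom for uniform $s\in\F_q^n$, with
\begin{equation}\label{eq.range}
n^{\lceil k/2\rceil+\Omega(1)}\ \text{rows}\qquad\text{and}\qquad \mu\le n^{-\Omega(1)}.
\end{equation}
Then Assumption \ref{ass} holds. To see this, write field elements in a basis over $\F_2$ and keep the
first bit of each sample. Take as blocks the bits of any $\lceil k/2\rceil$ unknowns, with
$n=\lfloor N^{1/\lceil k/2\rceil}\rfloor$. Deleting rows and adding independent noise preserve
pseudorandomness, so (\ref{eq.par}) can be met exactly. Subexponential security is preserved as well.
A concrete candidate is
\begin{equation}\label{eq.cand}
k=4,\qquad n<q\le 2n,\qquad \lceil n^{5/2}\rceil\ \text{rows},\qquad \mu=n^{-1/10},
\end{equation}
with supports and nonzero entries drawn uniformly and independently, and then fixed.

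\subsection{Seed expansion and partitioning}\label{sec.expand}

Write $y=As+e$, and regard its entries as integers in $\{0,1\}$. Let $h_i,h_i'\in\{0,1\}$ be the two
parities in (\ref{eq.row}). For integers $f,f'$, put $\xor(f,f')=f+f'-2ff'$. For any integers
$f_i,f_i'$, we have
\begin{equation}\label{eq.decomp}
y_i=\xor(f_i,f_i')+r_i^{(1)}+r_i^{(2)}+r_i^{(3)},
\end{equation}
where
\begin{align*}
r^{(1)}_i&=\xor(h_i,h_i')-\xor(f_i,h_i'),\\
r^{(2)}_i&=\xor(f_i,h_i')-\xor(f_i,f_i'),\\
r^{(3)}_i&=e_i\{1-2\,\xor(h_i,h_i')\}.
\end{align*}
We will choose $f_i$ to be linear in a short expansion of the label $u_{a(i)}$, and equal to $h_i$ for
most $i$. The same will hold for $f_i'$ and $u_{a'(i)}$. The first term of (\ref{eq.decomp}) is then
bilinear in the expansions and a constant. The three corrections vanish unless $f_i\ne h_i$,
$f_i'\neq h_i'$ or $e_i=1$, respectively. Each is stored after partitioning the rows into cells that
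contain few of its nonzero entries.

\section{Bilinear encoding algorithm}\label{sec.algo}

\subsection{Expansion step}\label{sec.step1}

Put $\Delta=\lceil N^\gamma\rceil$. Divide the rows into \emph{left groups} of at most $\Delta$ rows
with a common value of $a(i)$. At most $N+m/\Delta\le 3N$ groups are needed. Define \emph{right
groups} in the same way from $a'(i)$.

Choose a constant $\theta\in(0,1/2)$ with $(C+1)H(\theta)\le\gamma/2$, where $H$ is the binary
entropy. A block then has at most $2^{H(\theta)w}\le N^{\gamma/2}$ multilinear monomials of degree at
most $\theta w$. For uniform $u$, the integer $\sum_j\alpha_{ij}u_j$ lies in a fixed window of width
$\theta w$ except with probability
\begin{equation}\label{eq.eta}
\eta=2\exp(-\theta^2w/2)\le 2N^{-\theta^2C/2}.
\end{equation}
On that window, its parity is a polynomial of degree at most $\theta w$. A public list of $w+1$ shifts
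extends this from most labels to all labels. Lemma \ref{lem.group} gives the outcome: each group has
a feature map $\phi$ of length at most $(w+1)N^{\gamma/2}$, and each of its rows has an integer vector
$\xi_i$, such that $f_i=\ip{\xi_i}{\phi(u)}$ equals $h_i$ for all but $2\eta\Delta$ rows of the group.
We call the exceptional rows \emph{bad}.

\subsection{Correction step}\label{sec.step2}

Lemma \ref{lem.group} also partitions each group into at most $\lceil\eta\Delta\rceil$ cells, so that
every cell has $O(\log N)$ bad rows for every label. This gives one partition of the rows for
$r^{(1)}$ and another for $r^{(2)}$. For $r^{(3)}$, we use $\lceil m/b\rceil$ consecutive \emph{noise
cells} of at most $b$ rows. We call $e$ \emph{$\lambda$-spread} if it has at most $\lambda$ ones in
each noise cell. Such a vector is represented by listing its ones cell by cell.

Consider a partition into $R$ nonempty cells, and a vector with at most $J$ nonzero entries in each
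cell. Following \citet{JLS2021}, place a cell of size $\beta$ inside a square of side
$\lceil\sqrt\beta\rceil$. A nonzero entry is the outer product of a scaled unit vector and a unit
vector. We reserve $J$ such pairs, called \emph{slots}, for each cell, and set unused slots to zero.
The vector is then a fixed bilinear function of two vectors, each of length
\begin{equation}\label{eq.sparse}
J\sum_{\text{cells}}\lceil\sqrt{\beta}\rceil\le J(\sqrt{Rm}+R)\le 2J\sqrt{Rm}.
\end{equation}

\subsection{Algorithm and computational complexity}\label{sec.cost}

Algorithm \ref{alg} combines the two steps.

\begin{algorithm}[t]
\caption{$\Encode(s,e)$}\label{alg}
\begin{algorithmic}
\State Start two vectors $x$ and $x'$, each with first entry $1$.
\State \textbf{Expansion step}
\State\hspace{0.6cm}(a) For each left group, append the features of its label to $x$.
\State\hspace{0.6cm}(b) For each right group, append the features of its label to $x'$.
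\State\hspace{0.6cm}(c) Pad $x$ and $x'$ with zeros to a common length.
\State \textbf{Correction step}
\State\hspace{0.6cm}(a) List the bad rows of each left and right cell, and the ones of each noise cell.
\State\hspace{0.6cm}(b) For each listed row, compute the matching correction in (\ref{eq.decomp}).
\State\hspace{0.6cm}(c) Append the two vectors of each slot to $x$ and $x'$, respectively.
\end{algorithmic}
\end{algorithm}

A short seed is not enough for obfuscation. The seed must also be computed by a circuit that is
smaller than the output, so we cannot inspect every row to find the bad ones. However, a label has only
$O(\log N)$ bits. The bad rows can therefore be read from a table of polynomial size, whose cost is
shared among many calls. Amortization and sorting networks play a similar role in \citet{JLS2022}.

\begin{proposition}\label{prop.enc}
Fix $\gamma,\delta,C$. There are constants $0<\epsilon<\min(\gamma,\delta)$ and $c\ge1$ with the
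following property. For all large $N$, every $(N,w)$-two-block matrix $A$ with parameters
(\ref{eq.par}) and every integer $\lambda\ge1$, there are bilinear forms $B_1,\ldots,B_m$ on
$\Z^\ell\times\Z^\ell$, with $\ell\le\lambda mN^{-\epsilon}$, such that:
\begin{enumerate}
\item[(a)] For every $s$ and every $\lambda$-spread $e$, the pair $(x,x')=\Encode(s,e)$ satisfies
$x_1=x_1'=1$ and
\[
B_i(x,x')=(As+e)_i\in\{0,1\}\quad\text{over }\Z,\qquad i=1,\ldots,m.
\]
The coefficients of the forms and the entries of $x,x'$ are integers of absolute value at most $N^c$.
\item[(b)] For every $K$, one Boolean circuit of size
$(KmN^{-\epsilon}+N^c)\,\poly(\lambda,\log N,\log K)$ evaluates $\Encode$ on $K$ inputs.
\end{enumerate}
\end{proposition}

\subsection{Approximate vs exact expansion}\label{sec.exact}

The corrections cannot be dropped. The $0/1$-valued parities given by distinct nonzero vectors are
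linearly independent over $\mathbb R$. An exact linear expansion of a group with $\Delta$ distinct
nonzero vectors thus has length at least $\Delta$, which saves nothing. Allowing errors makes the seed
length independent of the alphabet size $2^w$. We can then work with $m$ far below $N2^w$, where the
attacks of \citet{Lombardi2017} and \citet{BBKK2018} on two-block generators do not apply.

\section{Quadratic Generators}\label{sec.security}

We first record the evidence for the candidate (\ref{eq.cand}). Over $\F_2$, sparse LPN is broken in
the range (\ref{eq.range}), but the threshold grows with the field. \citet{Kocurek2025} give a
polynomial-time spectral refutation from about $n(qn)^{k/2-1}$ equations, and sum-of-squares lower
bounds that match their density trade-off up to polylogarithmic factors. For (\ref{eq.cand}), the
threshold is about $n^3$, so the candidate lies below it by a factor of about $\sqrt n$. Another
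standard criterion is that all small sets of rows be independent \citep{Applebaum2017,Couteau2021}.
The candidate meets it.

\begin{proposition}\label{prop.dual}
For the matrix $M$ in (\ref{eq.cand}), with probability $1-O(n^{-1/10})$, every set of at most
$n^{1/5}$ rows is linearly independent over $\F_q$.
\end{proposition}

A \emph{quadratic generator with stretch $\epsilon_0$} consists, for infinitely many $L$, of quadratic
polynomials $Q_1,\ldots,Q_m$ in $L$ variables with $L^{1+\epsilon_0}\le m\le\poly(L)$, and a
distribution $\mathcal X$ on $\Z^L$. The coefficients and the seed entries must be integers bounded by
a polynomial in $L$. The hypothesis of \citet{BHJKS2019} concerns such generators and independent,
polynomially bounded integer perturbations $\delta_i$, each of which is not nearly constant. It asserts
that an efficient algorithm always distinguishes $(Q_i(x))_i$ from $(Q_i(x)+\delta_i)_i$ with constant
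advantage, for $x\sim\mathcal X$.

\begin{theorem}\label{thm.prg}
In each of the following cases, the stated generator exists for some $\epsilon_0>0$, and its seed is
samplable by polynomial-size circuits.
\begin{enumerate}
\item[(a)] Unconditionally, there is a quadratic generator with stretch $\epsilon_0$ whose outputs are
$L^{\epsilon_0}$-wise independent uniform bits, and every nonempty parity of whose outputs has bias at
most $\exp(-L^{\epsilon_0})$.
\item[(b)] Under Assumption \ref{ass}, there is a quadratic generator with stretch $\epsilon_0$ whose
output lies in $\{0,1\}^m$ and is indistinguishable from uniform.
\item[(c)] Under Assumption \ref{ass}, there is a quadratic generator with stretch $\epsilon_0$ for
which every polynomial-size circuit has advantage $o(1)$ in detecting independent uniform
perturbations $\delta_i\in\{0,1\}$. Hence the hypothesis of \citet{BHJKS2019} is false.
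\end{enumerate}
\end{theorem}

\section{Application to Obfuscation}\label{sec.io}

\begin{theorem}\label{thm.io}
Suppose that DLIN in symmetric bilinear groups of prime order and Assumption \ref{ass} both hold with
subexponential security. Then subexponentially secure iO exists for all polynomial-size circuits. In
particular, this follows from subexponential DLIN and subexponential sparse LPN in the range
(\ref{eq.range}) over a field of characteristic two and polynomial size.
\end{theorem}

The obfuscator is a family of polynomial-size circuits. The matrices $A_N$ and the tables derived from
them are built in.

As in earlier work, we construct functional encryption (FE) with a sublinear encryption circuit. In
FE, a key for a circuit $F$ and an encryption of $z$ reveal $F(z)$. The circuit $F$ is first garbled
into many small pieces. Each piece is then replaced by a randomized encoding in which every output bit
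reads four bits. The random tapes for these encodings come from independent noisy codewords: piece $i$
reads position $i$ of each codeword.

This arrangement is what makes degree two enough. A function of four bits is a linear combination of
their parities. A parity of tape bits is position $i$ of a \emph{sum} of noisy codewords, and that sum
is again a noisy codeword with spread noise. Proposition \ref{prop.enc} makes it bilinear in a short
seed. So every bit of every encoded piece is a bilinear form, and FE for bilinear forms evaluates it.
No further step is needed to lower the degree. Section \ref{sm.io} gives the construction and its
proof.

\section{Discussion}\label{sec.disc}

We have shown that noisy codewords of two-block matrices have short, efficiently computable bilinear
encodings over the integers. This gives quadratic PRGs with polynomial stretch, and reduces the
assumptions for iO from bilinear maps and two others to bilinear maps and one other. It also shows that
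the approach of \citet{Lin2017} through two-block generators can be carried out with parameters that
the known attacks do not reach.

The results have three limits. First, Assumption \ref{ass} is incomparable, as far as we know, with the
assumptions of \citet{JLS2022} and \citet{Ragavan2024}. Sparse LPN is most often assumed with fewer than
$n^{k/2}$ equations, and we need more. Section \ref{sec.security} gives evidence for hardness in this
range over large fields, but not a reduction from the usual range. Second, a random matrix has a short
dependency with inverse-polynomial probability. We therefore assume security for a fixed sequence of
matrices and give these to the obfuscator as advice. Third, the exponent $\epsilon$ is small, so the
construction is not practical. Open directions include a reduction from the usual range, explicit
matrices for Assumption \ref{ass}, and an analogue of Proposition \ref{prop.enc} for large prime fields.

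\newpage
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

Section \ref{sm.enc} proves Proposition \ref{prop.enc}. Section \ref{sm.prg} proves Proposition
\ref{prop.dual} and Theorem \ref{thm.prg}. Section \ref{sm.io} proves Theorem \ref{thm.io}.
Throughout, $N$ is large.

\appendix

\section{Proof of Proposition \ref{prop.enc}}\label{sm.enc}

The interpolation in the next lemma is due to \citet{Alman2017}, and covering by shifts is the device
of \citet{Lautemann1983}.

\begin{lemma}\label{lem.group}
Let $G$ be a set of at most $\Delta$ rows, with vectors $\alpha_i\in\F_2^w$. There are a map
$\phi:\F_2^w\to\{0,1\}^\rho$ with $\rho\le(w+1)N^{\gamma/2}$, and vectors $\xi_i\in\Z^\rho$ with entries
of absolute value at most $2^{4w}$, such that for every $u$ the set
\[
\Bad(u)=\{i\in G:\ \ip{\xi_i}{\phi(u)}\ne(\ip{\alpha_i}{u}\bmod 2)\}
\]
has at most $2\eta\Delta$ elements. Moreover, $G$ has a partition into at most $\lceil\eta\Delta\rceil$
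cells, each of which contains $O(\log N)$ elements of $\Bad(u)$ for every $u$.
\end{lemma}

\begin{proof}
\emph{Interpolation.} Put $D=\lfloor\theta w\rfloor$. Fix $\alpha\in\F_2^w$ of weight $|\alpha|$ and a
bit $\sigma$. Let $t_0=\lceil(|\alpha|-\theta w)/2\rceil$. Every integer $t$ with
$|t-|\alpha|/2|\le\theta w/2$ lies in $\{t_0,\ldots,t_0+D\}$. Let $d_j$ be the $j$th forward difference
at $t_0$ of the sequence $(t+\sigma)\bmod2$, so that $d_j\in\Z$ and $|d_j|\le2^j$. By Newton's formula,
\[
\pi(t)=\sum_{j=0}^Dd_j\binom{t-t_0}{j}
\]
equals $(t+\sigma)\bmod 2$ on $\{t_0,\ldots,t_0+D\}$. It takes integer values on all integers. For
$0\le t\le|\alpha|$, we have $|t-t_0|\le w$, so $|\binom{t-t_0}{j}|\le2^{w+j}$ and
$|\pi(t)|\le2^{2w+1}$.

Let $P_{\alpha,\sigma}$ be the multilinear polynomial that agrees with $\pi(\sum_j\alpha_jv_j)$ on
$v\in\{0,1\}^w$. Its degree is at most $D$. By M\"obius inversion, each coefficient is a signed sum of
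at most $2^w$ of its values. Hence the coefficients are integers of absolute value at most $2^{4w}$.

\emph{Shifts.} Call $v$ \emph{good} if
\begin{equation}\label{eq.window}
\Big|\sum_j\alpha_{ij}v_j-|\alpha_i|/2\Big|\le\theta w/2
\end{equation}
for all but at most $2\eta\Delta$ rows $i\in G$. For uniform $v$, Hoeffding's inequality shows that
(\ref{eq.window}) fails for a given $i$ with probability at most $\eta$. By Markov's inequality, at
least half of all $v$ are good. So, for any set of labels, some shift $z$ makes $u+z$ good for at least
half of the labels $u$ in the set. Choosing $z_0,\ldots,z_w$ greedily, we find that every $u$ has an
index $j$ with $u+z_j$ good.

The vector $\phi(u)$ has $w+1$ sections. For the first such $j$, section $j$ holds all multilinear
monomials of degree at most $D$ in the bits of $u+z_j$. The other sections are zero. For every $j$,
section $j$ of $\xi_i$ holds the coefficients of $P_{\alpha_i,\sigma}$, with
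$\sigma=\ip{\alpha_i}{z_j}\bmod 2$. If $v=u+z_j$ satisfies (\ref{eq.window}) for row $i$, then
\[
\ip{\xi_i}{\phi(u)}=(\ip{\alpha_i}{v}+\ip{\alpha_i}{z_j})\bmod 2=\ip{\alpha_i}{u}\bmod2 .
\]
This proves the bound on $\Bad(u)$. The bound on $\rho$ follows from the choice of $\theta$ and
$w\le(C+1)\log N$.

\emph{Cells.} Assign the rows independently and uniformly to $R=\lceil\eta\Delta\rceil$ cells. Put
$J=w+\lceil\log R\rceil+9=O(\log N)$. A given cell receives at least $J$ elements of a given $\Bad(u)$
with probability at most
\[
\frac{(2\eta\Delta/R)^J}{J!}\le\frac{2^J}{J!}\le2^{-J}.
\]
Since $2^wR\,2^{-J}<1$, some assignment works for all labels and all cells. Discard the empty cells.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.enc}]
Apply Lemma \ref{lem.group} to every left and right group. Let $f_i$ be the linear function of $x$
given by the left group of row $i$. Let $f_i'$ be the linear function of $x'$ given by its right group.
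Since $x_1=x_1'=1$,
\[
\xor(f_i,f_i')=f_ix_1'+x_1f_i'-2f_if_i'
\]
is a bilinear form. The vector $r^{(1)}$ is supported on the bad rows of the left groups. Similarly,
$r^{(2)}$ is supported on the bad rows of the right groups, and $r^{(3)}$ on the ones of $e$. Section
\ref{sec.step2} thus represents each of them bilinearly. Let $B_i$ be the sum of the four forms. By
(\ref{eq.decomp}), $B_i(x,x')=y_i$. Because $2^w=N^{O(1)}$, all coefficients and seed entries are
$N^{O(1)}$.

\emph{Length.} The features take $O(mN^{-\gamma/2}\log N)$ coordinates. The left and right partitions
each have at most $3N(\eta\Delta+1)=O\{m(\eta+N^{-\gamma})\}$ cells, with $O(\log N)$ slots per cell.
The noise partition has $O(mN^{-\delta})$ cells, with $\lambda$ slots per cell. Put
\[
\epsilon=\tfrac12\min\{\gamma/2,\ \theta^2C/4,\ \delta/2\}.
\]
By (\ref{eq.eta}) and (\ref{eq.sparse}), $\ell=O(\lambda mN^{-2\epsilon}\log N)\le\lambda
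mN^{-\epsilon}$. This proves (a).

\emph{Circuit size.} Consider a batch of $P_1$ lookups in a table with $P_2$ entries, where addresses
and values have at most $\beta$ bits. A circuit of size $(P_1+P_2)\poly(\beta,\log(P_1+P_2))$ answers
the batch, whether the table is fixed or is an input. It sorts entries and queries together by address
with a sorting network \citep{Batcher1968}, placing entries before queries. One scan copies each value
to the queries that follow it. A second sort restores the order of the queries.

We evaluate $\Encode$ on all $K$ inputs with a constant number of batches. The labels are wires of the
input.
\begin{enumerate}
\item A fixed table gives each feature from its group, its coordinate and the label.
\item A fixed table gives the row assigned to each left or right slot, or a blank, from the cell, the
slot number and the label. The rows assigned to noise slots are part of the input.
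\item For each slot, a fixed table gives the blocks $a(i),a'(i)$ of its row. Their labels are fetched
from the table of all $KN$ labels, addressed by input number and block.
\item A fixed table gives each coordinate of a slot from the type of correction, the row, the two
labels and the position of the coordinate within the slot.
\end{enumerate}
Every fixed table has addresses and values of $O(\log N)$ bits, and so has at most $N^c$ entries for a
large enough constant $c$. There are $O(K\ell)$ lookups, and $KN\le KmN^{-\epsilon}$. This proves (b).
\end{proof}

We also need to sample the noise without writing it out in full.

\begin{lemma}\label{lem.noise}
For every $\lambda\ge1$, a randomized circuit of size $\lceil m/b\rceil\poly(\lambda,\log N)$ outputs
the lists of a vector that is always $\lambda$-spread. Its distribution is within statistical distance
$2m2^{-\lambda}$ of the noise in Assumption \ref{ass}.
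\end{lemma}

\begin{proof}
A cell has more than $\lambda$ ones with probability at most $1/(\lambda+1)!\le2^{-\lambda}$. In each
cell, generate the first $\lambda$ ones from their geometric gaps, truncating gaps at the end of the
cell. A gap is sampled by binary search on $t\le b$, comparing a uniform number with $(1-1/b)^t$. The
power is computed by repeated squaring. With $O(\lambda+\log b)$ bits of precision, each gap has
statistical error at most $2^{-\lambda}/\lambda$. Sum the errors over the cells.
\end{proof}

\section{Proofs of Proposition \ref{prop.dual} and Theorem \ref{thm.prg}}\label{sm.prg}

\begin{proof}[Proof of Proposition \ref{prop.dual}]
Fix $t\le n^{1/5}$ rows, and consider dependencies in which all $t$ coefficients are nonzero. Every
column touched by these rows must be touched at least twice. So the number $v$ of touched columns is at
most $2t$. The probability of touching exactly $v$ columns is at most
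\[
\binom nv(v/n)^{4t}\le \mathrm e^v(v/n)^{4t-v}.
\]
Condition on the supports. A fixed coefficient vector annihilates each touched column with probability
at most $1/(q-1)$, independently across columns. As $q-1\ge n$, some coefficient vector annihilates all
of them with probability at most $\min(1,n^{t-v})$. The product of the two bounds is at most
$\mathrm e^{2t}(2t/n)^{3t}$, both when $v<t$ and when $t\le v\le2t$. Let $m_0=\lceil n^{5/2}\rceil$.
Summing over $v$, over the $\binom{m_0}t\le(\mathrm e m_0/t)^t$ sets of rows and over $t$ gives
\[
\sum_{1\le t\le n^{1/5}}2t\left(\frac{8\mathrm e^3m_0t^2}{n^3}\right)^t=O(n^{-1/10}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.prg}]
Given a two-block matrix $A$, apply Proposition \ref{prop.enc} with $\lambda=\lceil
N^{\epsilon/2}\rceil$. Let the seed be $\Encode(s,e)$, with $s$ uniform and $e$ from Lemma
\ref{lem.noise}. Pad it to $L=\lceil4mN^{-\epsilon/2}\rceil$ variables, and put $Q_i=B_i$. Then
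$N\le L\le m$, and $m\ge L^{1+\epsilon_0}$ for every fixed $\epsilon_0<\epsilon/4$. The output is
exactly $As+e$.

For (b), take $A$ from Assumption \ref{ass}. The sampled noise is within $2m2^{-\lambda}$ of the true
noise, so the output is pseudorandom.

For (a), take $n=\lfloor\sqrt N\rfloor$ and a matrix $M$ with the property in Proposition
\ref{prop.dual}. Form $A$ as in Section \ref{sec.setup}, with $\gamma=1/5$, $\delta=1/25$ and $C=2$.
Suppose that a set of rows of $A$ sums to zero, and let $M_0$ be the sum of the corresponding rows of
$M$. Then the first bit of $\ip{M_0}{s}$ vanishes for every $s\in\F_q^n$, which forces $M_0=0$. Hence
any $t=\lfloor n^{1/5}\rfloor\ge N^{1/11}$ rows of $A$ are independent over $\F_2$. It follows that
$As$ consists of $t$-wise independent uniform bits. The same holds after adding the independent vector
$e$. A nonempty parity of the outputs is unbiased unless the corresponding rows sum to zero. In that
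case it involves more than $t$ rows, and its bias is at most
\[
(1-2/b)^t+4m2^{-\lambda}\le\exp(-2N^{1/11-1/25})+4m2^{-\lambda}.
\]
Decreasing $\epsilon_0$ proves (a).

For (c), divide the outputs in (b) into $m'=\lfloor m/\tau\rfloor$ strings of $\tau=\lceil2\log
m\rceil$ bits, and read each string as a binary integer. These integers are quadratic polynomials of
the seed with polynomially bounded integer coefficients. After decreasing $\epsilon_0$, we still have
$m'\ge L^{1+\epsilon_0}$. By (b), they are indistinguishable from independent uniform elements of
$\{0,\ldots,2^\tau-1\}$, and this remains true if the perturbations are added to both. For uniform
elements, adding the perturbations changes the joint distribution by at most $m'2^{-\tau}\le1/m$. The
advantage is thus at most $1/m$ plus a negligible term.
\end{proof}

\section{Proof of Theorem \ref{thm.io}}\label{sm.io}

\subsection{Cited results}

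Let $\lambda$ be the security parameter. We use four published results. In the first three, the
reductions have polynomial loss, so subexponential assumptions give subexponential conclusions.

\medskip\noindent\textbf{Bilinear FE \citep{Wee2020}.} Under DLIN in a symmetric bilinear group of
odd prime order $p$, there is a public-key FE scheme for bilinear forms on $\Z_p^L\times\Z_p^L$. Its
encryption circuit has size $L\,\poly(\lambda)$. Decryption is perfectly correct for values in
$\{0,1\}$. For a message and polynomially many forms, the public key, the keys for the forms and the
ciphertext can be simulated efficiently from the forms and their values on the message.

\medskip\noindent\textbf{Garbling \citep{Yao1986,Lindell2009}.} Assume one-way functions exist, and let
$\nu\le S\le2^\lambda$. There is a circuit $U(z,\kappa,g)$ of size $\poly(\lambda,\nu)$, with
$z\in\{0,1\}^\nu$ and $\kappa\in\{0,1\}^\lambda$, with the following property. Every circuit $F$ of size
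$S$ on $\nu$ inputs efficiently determines descriptors $g_1,\ldots,g_{S'}$, with $S'=O(S)$. The list
$(U(z,\kappa,g_j))_j$ always determines $F(z)$ efficiently. If $F(z_0)=F(z_1)$ and $\kappa$ is uniform,
the lists for $z_0$ and $z_1$ are indistinguishable. This is Yao's construction with wire keys and
permutation bits derived from a pseudorandom function with key $\kappa$. A descriptor names one input,
gate or output, and $U$ returns the corresponding part of the garbled circuit.

\medskip\noindent\textbf{Local encodings \citep{AIK2006}.} Assume there is a PRG in $\mathsf{NC}^1$
with any positive stretch. Then every circuit $U$ has a randomized encoding $\hat U(\,\cdot\,;r)$ of
size $\poly(\lambda,|U|)$. Each output bit of $\hat U$ depends on at most four bits of its input and of
$r$. The value of $U$ can always be decoded efficiently from that of $\hat U$. For uniform $r$, the
value of $\hat U$ is indistinguishable from an efficient simulation given only the value of $U$.

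\medskip\noindent\textbf{FE implies iO \citep{Ananth2015,Bitansky2018}.} Suppose there is a perfectly
correct public-key FE scheme for circuits of size $S$ on $\nu$ inputs, whose encryption circuit has size
$S^{1-\epsilon'}\poly(\lambda,\nu)$ for a constant $\epsilon'>0$. Suppose that, for every
polynomial-size $F$ and all $z_0,z_1$ with $F(z_0)=F(z_1)$, encryptions of $z_0$ and $z_1$ are
subexponentially indistinguishable given the public key and one key for $F$. Then subexponentially
secure iO exists for all polynomial-size circuits.

\medskip
The next lemma supplies the hypotheses of the second and third results. It recycles the randomness of
the noise, as in \citet{AIK2008}.

\begin{lemma}\label{lem.nc1}
Assumption \ref{ass} implies a PRG in $\mathsf{NC}^1$, which is subexponentially secure if the
assumption is.
\end{lemma}

\begin{proof}
Put $j=\log b$. For $r\in\{0,1\}^{jm}$, let each entry of $e(r)$ be the conjunction of its own $j$ bits
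of $r$. Let $\Gamma$ be a uniform Toeplitz matrix over $\F_2$ that maps $jm$ bits to $jm-\lfloor
m/2\rfloor$ bits. The map
\[
(s,r,\Gamma)\mapsto(As+e(r),\ \Gamma,\ \Gamma r)
\]
is in $\mathsf{NC}^1$. It increases length because $d\le Nw=o(m)$. Except with probability
$\exp\{-m/(3b)\}$, the weight of $e(r)$ is at most $2m/b$. Given such a value of $e(r)$, the string $r$
is uniform on at least $(b-1)^{m-2m/b}=2^{jm-o(m)}$ values. By the leftover hash lemma, we may replace
$\Gamma r$ by an independent uniform string with statistical error $\exp(-N^{\Omega(1)})$. Assumption
\ref{ass} then replaces $As+e(r)$ by a uniform string.
\end{proof}

\subsection{Construction}

Take $\epsilon$ and $c$ from Proposition \ref{prop.enc}. Put $K=\lceil N^c\rceil$, and let $N$ be the
least integer with $N\ge\lambda$ and $Km\ge S'$. Add dummy descriptors on which $U$ is constant, so that
the descriptors can be indexed as $g_{j,i}$ with $j\le K$ and $i\le m$.

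Let $\hat U$ have $T$ random bits and $T'$ output bits. Both numbers are $\poly(\lambda,\nu)$. Output
$o$ reads some descriptor bits and a set $I_o$ of at most four coordinates of $(z,\kappa,r)$. The set
$I_o$ does not depend on the descriptor. For $V\subseteq I_o$, let $\chi_V(z,\kappa,r)$ be $-1$ raised
to the sum of the coordinates in $V$.

\medskip\noindent\textbf{Setup.} Run the setup of the bilinear FE scheme, for the vector length $L$
produced by encryption.

\medskip\noindent\textbf{Encryption of $z$.} Draw $\kappa$ uniformly. For $j\le K$ and $t\le T$,
independently draw a uniform $s^{j,t}$ and a $\lambda$-spread $e^{j,t}$ from Lemma \ref{lem.noise}.
These define tapes $r^{j,i}\in\{0,1\}^T$ by
\[
r^{j,i}_t=(As^{j,t}+e^{j,t})_i ,
\]
but the tapes are not computed. For every $j\le K$, $o\le T'$ and $V\subseteq I_o$, do the following.
\begin{enumerate}
\item Let $s$ and $e$ be the sums modulo two of $s^{j,t}$ and $e^{j,t}$ over the tape coordinates $t$
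in $V$. The vector $e$ is $4\lambda$-spread.
\item Let $\sigma$ be $-1$ raised to the sum of the coordinates of $(z,\kappa)$ in $V$.
\item Compute $(x,x')=\Encode(s,e)$ with parameter $4\lambda$, and form the pair $(\sigma x,x')$.
\end{enumerate}
Concatenate the first members of all pairs, and separately the second members. Reduce modulo $p$, and
encrypt the two vectors with the bilinear FE scheme.

\medskip\noindent\textbf{Key for $F$.} Evaluate the bilinear form $x_1x_1'-2B_i(x,x')$ on the pair
indexed by $(j,o,V)$. By Proposition \ref{prop.enc}(a), its value is
\begin{equation}\label{eq.char}
\sigma\{1-2(As+e)_i\}=\chi_V(z,\kappa,r^{j,i}).
\end{equation}
The Fourier expansion of a Boolean function of at most four bits gives
\begin{equation}\label{eq.fourier}
\hat U_o(z,\kappa,g_{j,i};r)=\sum_{V\subseteq I_o}\omega_{j,i,o,V}\,\chi_V(z,\kappa,r).
\end{equation}
The coefficients depend only on $F$, and $16\,\omega_{j,i,o,V}\in\Z$. Since $p$ is odd,
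(\ref{eq.char}) and (\ref{eq.fourier}) give a bilinear form over $\Z_p$ whose value on the encrypted
vectors is the bit $\hat U_o(z,\kappa,g_{j,i};r^{j,i})$. The key for $F$ consists of the keys for these
forms, for all $(j,i,o)$.

\medskip\noindent\textbf{Decryption.} Recover every value $\hat U(z,\kappa,g_{j,i};r^{j,i})$. Decode it
to $U(z,\kappa,g_{j,i})$, and evaluate the garbled circuit.

\subsection{Correctness, size and security}

\emph{Correctness.} The sampled noise is always spread, and every decoding step is exact. The scheme is
therefore perfectly correct.

\emph{Size.} We have $\log N=O(\lambda)$ and $\log K=O(\lambda)$. Drawing the secrets and the noise
lists, and adding them in step 1, costs
\[
K(Nw+\lceil m/b\rceil)\,\poly(\lambda,\nu)\le KmN^{-\epsilon}\,\poly(\lambda,\nu).
\]
Here lists are added cell by cell, by merging them and cancelling repeated rows in pairs. There are at
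most $16T'K$ calls to $\Encode$. By Proposition \ref{prop.enc}(b) and $K\ge N^c$, they have the same
total cost. The vector length satisfies $L\le64\lambda T'KmN^{-\epsilon}$, so the bilinear FE
encryption has the same cost as well. Put $a=c+1+\gamma$. Then $Km=\Theta(N^a)$ and
$N=O(\lambda+S^{1/a})$. The whole encryption circuit thus has size
\[
N^{a-\epsilon}\poly(\lambda,\nu)\le S^{1-\epsilon/a}\,\poly(\lambda,\nu).
\]

\emph{Security.} Fix $F,z_0,z_1$ of size polynomial in $\lambda$, with $F(z_0)=F(z_1)$. Start from the
public key, the key for $F$ and an encryption of $z_0$. Make the following changes in order.
\begin{enumerate}
\item Simulate the bilinear FE scheme. The view is now generated from $F$ and the values
$\hat U(z_0,\kappa,g_{j,i};r^{j,i})$ alone. It depends on the secrets and the noise only through the
tapes.
\item Replace each $e^{j,t}$ by the true noise of Assumption \ref{ass}. By Lemma \ref{lem.noise}, the
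statistical distance is at most $2KTm2^{-\lambda}$.
\item Replace the $KT$ independent vectors $As^{j,t}+e^{j,t}$ by uniform vectors, one at a time, using
Assumption \ref{ass}. The tapes are now uniform, mutually independent and independent of $\kappa$.
\item Replace each of the $Km$ local encodings by its simulation from $U(z_0,\kappa,g_{j,i})$, one at a
time.
\item Replace $(U(z_0,\kappa,g_{j,i}))_{j,i}$ by $(U(z_1,\kappa,g_{j,i}))_{j,i}$, using the security of
garbling.
\end{enumerate}
Undoing the first four changes leads to a real encryption of $z_1$. Since $\lambda\le
N\le\poly(\lambda)$, there are polynomially many hybrids, and every reduction has polynomial size. Each
hybrid has advantage at most $2^{-\lambda^\zeta}$, for a constant $\zeta>0$ that depends only on the
assumptions. The total advantage is at most $2^{-\lambda^{\zeta/2}}$ for large $\lambda$.

The scheme meets the hypotheses of the fourth cited result with $\epsilon'=\epsilon/a$. This proves the
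first assertion of Theorem \ref{thm.io}. The second follows from the reduction in Section
\ref{sec.setup}. \qed

\end{document}
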